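\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\MMSE}{\mathsf{MMSE}}
\newcommand{\Corr}{\mathsf{Corr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\rmd}{\,\mathrm{d}}

\title{Low-Degree Optimality of Spectral Denoising at Extensive Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Matrices whose rank grows with their dimension arise in dictionary learning and covariance estimation. We consider the model $Y=\theta XX^\top/n+W$, where $W$ is Gaussian noise and $X\in\R^{n\times m}$ has i.i.d.\ centered sub-Gaussian entries. When $m$ is proportional to $n$, it has been predicted that efficient algorithms cannot use the law of the entries to improve on eigenvalue shrinkage. We prove this prediction for polynomial estimators of degree up to $n^c$, and determine their exact asymptotic error at every signal-to-noise ratio. The result extends to sublinear ranks, for example to $m\ge n^{1/2+\delta}$ for symmetric priors. For sparse discrete priors, unrestricted estimators do strictly better, so the model has a statistical-to-computational gap in the low-degree framework.
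\end{abstract}

\tableofcontents

\section{Introduction}

Explaining a noisy matrix by many hidden features is a basic task in statistics and machine learning. A standard model for it is $Y=\theta XX^\top/n+W$, where the $m$ columns of $X\in\R^{n\times m}$ are the features, their entries are drawn from a known prior, and $W$ is noise. For fixed $m$, the optimal error is known \cite{LM19}, and message passing algorithms can exploit a non-Gaussian prior to outperform spectral methods. In dictionary learning, however, the number of features is comparable to the dimension \cite{KKMSZ16}. This is the regime of \emph{extensive rank}.

At extensive rank, the problem is understood mainly for rotationally invariant priors, such as the Gaussian one \cite{MKMZ22,BM22,PBM24}. There the best estimator of $XX^\top/n$ is the \emph{rotationally invariant estimator} of \cite{BABP16}, which keeps the eigenvectors of $Y$ and modifies its eigenvalues. Semerjian \cite{Sem24} recovered this estimator as a limit of optimal polynomials of fixed degree. He conjectured that its optimality persists beyond invariant priors, and gave partial evidence for factors with i.i.d.\ entries. Using simulations and mean-field theory, Barbier, Camilli, Ko, and Okajima \cite{BCKO25} predicted that for discrete priors it can be beaten once the signal is strong enough, but that doing so is algorithmically hard.

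Predictions of this kind are commonly tested against \emph{low-degree polynomial estimators} \cite{SW22}. At rank one, the exact low-degree error was found in \cite{MW22} for constant degree and in \cite{Li26,FJSW26} for growing degree. Sohn and Wein \cite{SW25} allow the rank to grow, and prove that low-degree estimation is trivial below the spectral threshold $\theta=1$. These works leave open whether, at large rank, a polynomial of growing degree can outperform a nontrivial spectral estimator.

We show that it cannot. Up to degree $n^c$, the best polynomial has the same asymptotic error as the rotationally invariant estimator, for every prior in our model and every value of $\theta$. Our starting point is the method by which Mao, Wein, and Zhang \cite{MWZ23} proved hardness of recovery for planted dense cycles in a regime where detection is easy.

\paragraph{Notation}
We write $[n]=\{1,\dots,n\}$, $(m)_k=m(m-1)\cdots(m-k+1)$, and $[A,B]=AB-BA$. For matrices and tensors, $\langle\cdot,\cdot\rangle$ and $\|\cdot\|_F$ are the entrywise inner product and norm, and $\|\cdot\|$ is the operator norm. For a random variable, $\|\cdot\|_2$ is the $L^2$ norm. A multi-index $\alpha=(\alpha_e)$ has $|\alpha|=\sum_e\alpha_e$, $\alpha!=\prod_e\alpha_e!$, and $c^\alpha=\prod_e c_e^{\alpha_e}$. The constant $C$ depends only on the fixed parameters of the model and may change between occurrences. Throughout, $n$ is sufficiently large.

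\section{Models and main results}

\subsection{Spiked matrices of growing rank}

\begin{definition}[Model]\label{def:model}
Fix $\theta>0$, $\gamma\in[0,\infty)$, and a sub-Gaussian distribution $\sP$ with mean $0$ and variance $1$. Let $m=m_n$ satisfy $m/n\to\gamma$. Let $X\in\R^{n\times m}$ have i.i.d.\ entries from $\sP$, and call its columns $x^{(1)},\dots,x^{(m)}$. Let $W=(G+G^\top)/\sqrt{2n}$, where $G\in\R^{n\times n}$ is independent of $X$ and has i.i.d.\ standard Gaussian entries. The observation is
$$Y=\theta M+W,\qquad M:=XX^\top/n .$$
\end{definition}

Fix an integer $s\ge3$ such that the first $s-1$ moments of $\sP$ agree with those of a standard Gaussian. The choice $s=3$ is always valid, and $s=4$ is valid for symmetric priors. Our lower bounds assume that
\begin{equation}\label{eq:rank}
m\ge n^{2/s+\delta}\quad\text{for a constant }\delta>0 .
\end{equation}
This holds automatically at extensive rank, that is, when $\gamma>0$.

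\begin{definition}[Spectral error]\label{def:error}
For $\gamma>0$, let $\mu$ be the limiting spectral distribution of $Y$. It is the free convolution of a scaled Marchenko--Pastur law with the semicircle law. Set
$$\xi(y):=2\,\mathrm{p.v.}\!\int\frac{\rmd\mu(z)}{y-z},\qquad
\cE(\theta,\gamma):=\frac{1}{\gamma\theta^2}\Big(1-\int\xi^2\rmd\mu\Big).$$
For $\gamma=0$, set $\cE(\theta,0):=1-(1-\theta^{-2})_+^2$.
\end{definition}

The number $\cE(\theta,\gamma)$ does not depend on $\sP$, and it is positive (Proposition~\ref{prop:spectral}). It is the error of the rotationally invariant estimator $(Y-\xi(Y))/\theta$ if $\gamma>0$, and of principal component analysis if $\gamma=0$.

We consider two tasks. The first is to learn the features. Since the columns of $X$ are unordered, we encode them in symmetric tensors.

\begin{problem}[Factorization]\label{prob:factor}
Given the noiseless matrix $M$ and an integer $r\ge3$, estimate
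$$K_r:=n^{-r/2}\sum_{a=1}^m (x^{(a)})^{\otimes r}.$$
\end{problem}

The main example is $K_4$, which does not depend on the signs of the columns and satisfies $\E\|K_4\|_F^2\ge m$. We use the same formula to define $K_0=m$, $K_1$, and $K_2=M$.

\begin{problem}[Denoising]\label{prob:denoise}
Given $Y$, estimate $M$.
\end{problem}

\subsection{Overview of results}

A matrix- or tensor-valued function has degree at most $D$ if each of its entries is a polynomial of degree at most $D$. We measure performance in the two problems by
$$\Corr_{\le D}(K_r):=\sup_{\deg F\le D}\frac{\E\langle F(M),K_r\rangle}{(\E\|F(M)\|_F^2)^{1/2}},
\qquad
\MMSE_{\le D}:=\inf_{\deg F\le D}\frac1m\E\|F(Y)-M\|_F^2 .$$
We write $\MMSE$ for the second infimum taken over all measurable $F$.

\begin{theorem}[Summary]\label{thm:main}
Assume the model of Definition~\ref{def:model} and condition \eqref{eq:rank}. There is a constant $c=c(s,\delta)>0$ such that the following holds whenever $D\le n^c$ and $D/\log n\to\infty$.
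\begin{itemize}
\item \textbf{(Factorization)} For each fixed $r\ge3$, we have $\Corr_{\le D}(K_r)=o(\sqrt m)$.
\item \textbf{(Denoising)} We have $\MMSE_{\le D}\to\cE(\theta,\gamma)$.
\item \textbf{(Gap)} If $\sP$ has finite support and entropy $H(\sP)$, in nats, then $\MMSE\le4H(\sP)/\theta^2$.
\end{itemize}
\end{theorem}

\begin{proof}
By \eqref{eq:rank}, we can fix $\varepsilon=\varepsilon(s,\delta)\in(0,1/9]$ and define $D_*$ so that
\begin{equation}\label{eq:eps}
n\le m^{(1-\varepsilon)s/2},\qquad D_*:=\lfloor m^{\varepsilon/30}\rfloor .
\end{equation}
Choose $c$ with $n^c\le D_*/2$, and apply Theorems~\ref{thm:factor}, \ref{thm:lower}, \ref{thm:upper}, and~\ref{thm:bayes}.
\end{proof}

To see the gap, fix any $\theta$ and $\gamma$, and let $\sP$ put mass $q/2$ on each of $\pm q^{-1/2}$ and the remaining mass on $0$. As the constant $q$ tends to $0$, so does the optimal error, while the low-degree error stays at $\cE(\theta,\gamma)$. For any finitely supported prior, including random signs, Theorem~\ref{thm:bayes} gives a gap for all large $\theta$ along a subsequence of $n$.

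Detecting that the prior is not Gaussian can nevertheless be easy. The diagonal entries of $\sqrt n\,Y$ are i.i.d., with variance tending to $2+\theta^2\gamma(\E X_{11}^4-1)$. For $\gamma>0$, their sample variance therefore reveals the fourth moment of $\sP$. Thus Theorem~\ref{thm:main} does not follow from indistinguishability of two priors.

\paragraph{Technical contributions}
Building on \cite{SW22}, the recovery lower bound of \cite{MWZ23} has three steps. It bounds the correlation by coefficients $\rho_\alpha$ that solve a triangular system indexed by graphs, shows that $\rho_\alpha=0$ unless the graph has a suitable shape, and estimates the remaining coefficients crudely. We follow this plan with a different triangular system. The systems in \cite{SW22,MWZ23} bound the norm of a polynomial from below using only the ambient noise. In our model this leaves long paths in the expansion, whose weights grow exponentially when $\theta$ is large. We instead use the fluctuations of the signal, through Bessel's inequality as in \cite{SW25}. Our system amounts to expanding in the mean parameters of an exponential family, and in it all vertices of degree less than $s$ disappear, apart from the roots. Related cancellations are familiar in physics, from two-particle irreducible diagrams \cite{CJT74} and the inverse Ising problem \cite{SM09}.

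The second contribution turns this crude bound into an exact constant. We show that hardness of factorization forces an optimal polynomial denoiser to nearly commute with $Y$, and that no such denoiser can beat the spectral error.

\paragraph{Open problems}
Our lower bounds concern polynomials. They are evidence about general efficient algorithms and not a proof, as the low-degree heuristic has exceptions \cite{Mao26}. We have not optimized the exponent $c$.

We expect the exponent $2/s$ in \eqref{eq:rank} to be optimal when $s$ is the order of the first non-Gaussian moment, but we do not prove this. Once the column space of $X$ is known, finding the columns resembles independent component analysis with $n$ samples in dimension $m$. For $s=4$, the computational threshold of that problem is $n\asymp m^2$ \cite{AY25}. It would also be interesting to treat rectangular products and nonlinear observations.

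\section{The factorization problem}

\subsection{Sums of independent terms}

The matrix $M$ is a sum of $m$ i.i.d.\ terms. We begin with a bound for any observation of this form.

\begin{definition}\label{def:sum}
Let $x,x^{(1)},\dots,x^{(m)}$ be i.i.d. Let $\phi=(\phi_e)$ be a finite family of functions that are centered and orthonormal under the law of $x$, and let $h$ be another function. Assume that $h(x)$ and each $\phi_e(x)$ have moments of all orders. The observation is $T:=\sum_a\phi(x^{(a)})$, and the estimand is $\sum_a h(x^{(a)})$.
\end{definition}

For indeterminates $J=(J_e)$ and a function $g$, define the formal power series
$$Z(J):=\E\, e^{\langle J,\phi(x)\rangle},\qquad
\langle g\rangle_J:=\frac{\E[g(x)e^{\langle J,\phi(x)\rangle}]}{Z(J)},\qquad
c_e(J):=\langle\phi_e\rangle_J .$$
By orthonormality, $c_e(J)=J_e+(\text{terms of degree at least }2)$. Hence there is a unique power series $R(c)=\sum_\alpha\rho_\alpha c^\alpha$ such that
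\begin{equation}\label{eq:R}
\langle h\rangle_J=R(c(J)).
\end{equation}
Explicitly, let $h_\alpha$ and $P_{\alpha\beta}$ be the coefficients of $J^\alpha$ in $\langle h\rangle_J$ and in $c(J)^\beta$. Then
$$\rho_\alpha=h_\alpha-\sum_{|\beta|<|\alpha|}\rho_\beta P_{\alpha\beta}.$$
This is our counterpart of the recursion in \cite{MWZ23}.

\begin{proposition}\label{prop:general}
In the setting of Definition~\ref{def:sum}, every polynomial $f$ of degree at most $D\le m$ satisfies
$$\Big(\E\Big[f(T)\sum_{a=1}^m h(x^{(a)})\Big]\Big)^2\le m^2\,\E[f(T)^2]\sum_{|\alpha|\le D}\rho_\alpha^2\,\frac{\alpha!}{(m)_{|\alpha|}} .$$
\end{proposition}

\subsection{Lower bound}\label{sec:factor-lower}

\begin{theorem}[Factorization lower bound]\label{thm:factor}
Consider Problem~\ref{prob:factor} under \eqref{eq:eps}. For all $3\le r\le2D_*$,
$$\Corr_{\le D_*}(K_r)\le m^{1/2-\varepsilon r/4}.$$
\end{theorem}

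The geometric decay in $r$ will be needed for denoising. Both results of this section are proved in Section~\ref{sec:pf-factor}. Here we describe how the proposition applies.

Let $x\sim\sP^{\otimes n}$. Let $Q_2$ be the orthonormal polynomial of degree two for $\sP$, and take
$$\phi_i=x_i,\qquad \phi_{ij}=x_ix_j\quad(i<j),\qquad \phi_{ii}=Q_2(x_i).$$
If $\sP$ is supported on two points, then $Q_2$ does not exist and we omit the $\phi_{ii}$. In either case, $1$ and the $\phi_e$ form an orthonormal basis of the polynomials of degree at most two in $L^2(\sP^{\otimes n})$. In particular, $M$ is an affine function of $T$.

A multi-index $\alpha$ is now a multigraph on $[n]$ with half-edges $i$, edges $ij$, and loops $ii$. Let $d_i(\alpha)$ be the degree of vertex $i$, with loops counted twice. Equivalently, it is the degree of $\phi^\alpha$ in $x_i$. Note that $\sum_i d_i(\alpha)\le2|\alpha|$.

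For an entry of $K_r$, we take $h=x_{i_1}\cdots x_{i_r}$ and call $i_1,\dots,i_r$ the roots. We will show that $\rho_\alpha=0$ if some other vertex has degree between $1$ and $s-1$. In Proposition~\ref{prop:general}, each non-root vertex of $\alpha$ then contributes $n$ choices and a weight of at most $m^{-s/2}$. This is the source of \eqref{eq:rank}.

\section{The denoising problem}

\subsection{Lower bound}

\begin{theorem}[Denoising lower bound]\label{thm:lower}
Consider Problem~\ref{prob:denoise} under \eqref{eq:eps}. If $D\le D_*/2$, then
$$\liminf_{n\to\infty}\MMSE_{\le D}\ge\cE(\theta,\gamma).$$
\end{theorem}

The proof, given in Section~\ref{sec:pf-lower}, runs as follows. For the Gaussian prior, rotational invariance makes $\E[M\mid Y]$ commute with $Y$, so $[Y,M]$ is orthogonal to every function of $Y$. For a general prior, we express the correlation of $[Y,M]$ with a polynomial through the higher cumulants of $\sP$ and the tensors $K_r$. Theorem~\ref{thm:factor} makes this correlation small (Proposition~\ref{prop:rotation}). It follows that, for a suitable degree, the optimal polynomial nearly commutes with $Y$.

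Such an estimator is concentrated near the diagonal in an eigenbasis of $Y$, so it misses the part of $M$ that lies away from the diagonal. To measure that part, let $(\lambda_k,u_k)$ be orthonormal eigenpairs of $Y$, and define a measure on $\R^2$ by
\begin{equation}\label{eq:nu}
\nu_n:=\frac1m\E\sum_{k,l}\langle u_k,Mu_l\rangle^2\,\delta_{(\lambda_k,\lambda_l)} .
\end{equation}
Proposition~\ref{prop:spectral} shows that the limit of $\nu_n$ has mass exactly $\cE(\theta,\gamma)$ off the diagonal.

\subsection{Upper bound}

The lower bound points to estimators that are functions of the matrix $Y$. The next result is a polynomial version of the known spectral estimators; see \cite{BABP16,PBM24,Sem24}.

\begin{theorem}[Denoising upper bound]\label{thm:upper}
Consider Problem~\ref{prob:denoise}. If $D/\log n\to\infty$, then $\limsup_n\MMSE_{\le D}\le\cE(\theta,\gamma)$. For $\gamma>0$, it suffices that $D\to\infty$.
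\end{theorem}

Unrestricted estimators do better for discrete priors, because the entropy of $X$ limits the information that $Y$ can carry. An entropy argument of this kind appears in \cite{BCKO25}.

\begin{theorem}[Unrestricted estimators]\label{thm:bayes}
Suppose that $\sP$ has finite support. Then $\MMSE\le4H(\sP)/\theta^2$. Moreover, there is $\theta_0$ such that $\liminf_n\MMSE<\cE(\theta,\gamma)$ for all $\theta\ge\theta_0$.
\end{theorem}

Both theorems are proved in Section~\ref{sec:pf-upper}.

\section{Additional proofs}

\subsection{Factorization lower bound}\label{sec:pf-factor}

\begin{proof}[Proof of Proposition~\ref{prop:general}]
For $|\alpha|=k\le D$, list the elements of $\alpha$ with multiplicity as $e_1,\dots,e_k$, and put $\psi_\alpha:=\prod_{a=1}^k\phi_{e_a}(x^{(a)})$. Independence gives the formal identities
$$\E[h(x^{(1)})e^{\langle J,T\rangle}]=Z(J)^m\langle h\rangle_J,\qquad
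\E[\psi_\alpha e^{\langle J,T\rangle}]=Z(J)^m c(J)^\alpha .$$
By \eqref{eq:R}, the series
$$\E\Big[\Big(h(x^{(1)})-\sum_{|\alpha|\le D}\rho_\alpha\psi_\alpha\Big)e^{\langle J,T\rangle}\Big]
=Z(J)^m\sum_{|\alpha|>D}\rho_\alpha c(J)^\alpha$$
has no term of degree at most $D$. Comparing coefficients, we obtain
$$\E[h(x^{(1)})f(T)]=\sum_{|\alpha|\le D}\rho_\alpha\,\E[\psi_\alpha f(T)].$$
Since $T$ is symmetric in $x^{(1)},\dots,x^{(m)}$, we may replace $h(x^{(1)})$ by $\frac1m\sum_a h(x^{(a)})$, and $\psi_\alpha$ by its average $\bar\psi_\alpha$ over permutations of these variables.

The products $\prod_{a\in S}\phi_{e_a}(x^{(a)})$, over all $S\subseteq[m]$ and all $(e_a)_{a\in S}$, are orthonormal. The function $\bar\psi_\alpha$ is the average of $(m)_k/\alpha!$ of them, and different $\alpha$ use different products. Hence the $\bar\psi_\alpha$ are orthogonal with $\|\bar\psi_\alpha\|_2^2=\alpha!/(m)_k$. The Cauchy--Schwarz inequality gives the claim.
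\end{proof}

For the rest of this subsection, $\phi$ is the family from Section~\ref{sec:factor-lower}. For $I=(i_1,\dots,i_r)\in[n]^r$, let $\rho^I_\alpha$ be the coefficients associated with $h=x_{i_1}\cdots x_{i_r}$.

\begin{lemma}\label{lem:zero}
We have $\rho^I_\alpha=0$ if some vertex $i$ satisfies one of the following:
\begin{enumerate}
\item $i$ appears exactly once in $I$, and $d_i(\alpha)=0$;
\item $i$ does not appear in $I$, and $1\le d_i(\alpha)\le s-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $i$. Let $\cI_w$ be the ideal of formal power series that involve only monomials $\alpha$ with $d_i(\alpha)\ge w$. We first show that, for any power series $S$,
\begin{equation}\label{eq:filtration}
S\in\cI_w\quad\Longleftrightarrow\quad S(c(J))\in\cI_w .
\end{equation}
The coefficient of $J^\alpha$ in $\E[\phi_e e^{\langle J,\phi\rangle}]$ is $\E[\phi_e\phi^\alpha]/\alpha!$. It vanishes if $d_i(\alpha)<d_i(e)$, by orthogonality in the variable $x_i$. Hence $c_e(J)\in\cI_{d_i(e)}$. Since $\cI_w\cI_{w'}\subseteq\cI_{w+w'}$, the forward implication follows. For the converse, work modulo all terms of total degree greater than an arbitrary integer. On this finite-dimensional space, $S\mapsto S(c(J))$ is a linear bijection. It maps the image of $\cI_w$ into itself, and therefore onto itself. This proves \eqref{eq:filtration}.

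In the first case, $\E x_i=0$ gives $\langle h\rangle_J\in\cI_1$. Thus $R\in\cI_1$ by \eqref{eq:filtration}, as required.

In the second case we integrate out $x_i$. Put $\Lambda:=\sum_{j\ne i}J_{ij}x_j$, and consider
$$\E_{x_i}\exp\big(x_i(\Lambda+J_i)+J_{ii}Q_2(x_i)\big),$$
where the last term is absent for two-point priors. The coefficient of $J^\alpha$ in this series involves moments of $x_i$ only up to order $d_i(\alpha)$. Modulo $\cI_s$, we may therefore replace $x_i$ by a standard Gaussian. The Gaussian integral equals $a_0\exp(a_1\Lambda+a_2\Lambda^2)$, where $a_0,a_1,a_2$ are power series in $(J_i,J_{ii})$ and $a_0(0)=1$. The exponent has degree at most two in the other coordinates of $x$. So, almost surely,
$$a_1\Lambda+a_2\Lambda^2=b_0+\sum_{e\not\ni i}b_e\phi_e(x),$$
where $b_0$ and the $b_e$ are power series in $J$ without constant term.

Define $J'_e:=J_e+b_e$ for $e\not\ni i$, and $J'_e:=0$ for $e\ni i$. The factor $a_0e^{b_0}$ cancels between numerator and denominator, so
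$$\langle g\rangle_J\equiv\langle g\rangle_{J'}\pmod{\cI_s}$$
for every polynomial $g$ that does not involve $x_i$. In particular, $c_e(J')\equiv c_e(J)$ for $e\not\ni i$. For $e\ni i$ we have $c_e(J')=0$, because $c_e\in\cI_1$.

Let $R_0$ be obtained from $R$ by setting to zero all variables $c_e$ with $e\ni i$. Then
$$R(c(J))=\langle h\rangle_J\equiv\langle h\rangle_{J'}=R_0(c(J'))\equiv R_0(c(J))\pmod{\cI_s}.$$
By \eqref{eq:filtration}, $R-R_0\in\cI_s$, which is the second claim.
\end{proof}

\begin{lemma}\label{lem:coef}
If $|\alpha|=k$ and $L:=k+r$, then $|\rho^I_\alpha|\le(CL)^{4L}$.
\end{lemma}

\begin{proof}
Let $V$ be the set of vertices that occur in $I$ or in $\alpha$, so that $|V|\le2L$. If $J$ is supported on indices inside $V$, then so is $c(J)$. Hence we may compute $\rho^I_\alpha$ in the model with vertex set $V$. That model has $N\le5L^2$ indices $e$.

The $\phi_e$ are uniformly sub-exponential. By convexity, $\E\exp(\frac{t_0}{N}\sum_e|\phi_e|)\le2$ for a constant $t_0>0$. Consequently, there is $r_0=1/(CN)\le1$ such that $\|e^{\langle J,\phi\rangle}-1\|_2\le1/2$ for all complex $J$ with $|J|_\infty\le r_0$. On this polydisc, $\langle g\rangle_J$ is holomorphic and bounded by $3\|g\|_2$.

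Write $c(J)=J+u(J)$. The map $u$ is bounded by $4$ and vanishes to second order at $0$. The Schwarz lemma gives $|u(J)|_\infty\le4|J|_\infty^2/r_0^2$. By Cauchy's estimate, $u$ is $\frac12$-Lipschitz on the polydisc of radius $r_1:=r_0^2/32$. For $|c|_\infty\le r_1/2$, the map $J\mapsto c-u(J)$ is thus a contraction of that polydisc. Its fixed point $J(c)$ is a uniform limit of holomorphic functions of $c$, so it is holomorphic.

It follows that $R(c)=\langle h\rangle_{J(c)}$ is holomorphic and bounded by $3\|h\|_2$ for $|c|_\infty<r_1/2$. H\"older's inequality gives $\|h\|_2\le(Cr)^{r/2}$. By Cauchy's estimate again,
$$|\rho_\alpha^I|\le3(Cr)^{r/2}(2/r_1)^k\le(CL)^{4L}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:factor}]
Apply Proposition~\ref{prop:general} to each entry of $K_r$, and then the Cauchy--Schwarz inequality over the entries. Since $\alpha!/(m)_k\le(2k/m)^k$ for $|\alpha|=k\le D_*$,
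\begin{equation}\label{eq:corr-sum}
\Corr_{\le D_*}(K_r)^2\le\frac{m^2}{n^r}\sum_{k=0}^{D_*}\Big(\frac{2k}{m}\Big)^k\sum_{I\in[n]^r}\sum_{|\alpha|=k}(\rho^I_\alpha)^2 .
\end{equation}
Consider a nonzero term, and let $L=k+r$. Let $v_0\le r$ be the number of distinct roots, and let $v_1$ be the number of other vertices of $\alpha$. By Lemma~\ref{lem:zero}, each root occurs at least twice in $I$ and $\alpha$ together, and each other vertex has degree at least $s$. Thus $2v_0+sv_1\le r+2k$. Setting $t:=r/2+k-v_0$, we get
$$t\ge sv_1/2\ge0,\qquad L\le t+3r/2 .$$
By \eqref{eq:eps}, $n^{v_1}\le m^{(1-\varepsilon)t}$. Since $m\le Cn$, we also have $n^{v_0-r}\le C^rm^{v_0-r}$. Therefore
$$m^{2-k}\,n^{v_0+v_1-r}\le C^rm^{2-r/2-\varepsilon t}\le C^rm^{1-r/6-\varepsilon t}\le C^rm^{1-\varepsilon L},$$
where we used $r\ge3$ and then $\varepsilon\le1/9$.

For given $k,v_0,v_1$, there are at most $n^{v_0+v_1}(5L^2)^L$ pairs $(I,\alpha)$. For given $k$, there are at most $C^L$ choices of $(v_0,v_1)$. Substituting these bounds and Lemma~\ref{lem:coef} into \eqref{eq:corr-sum} yields
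$$\Corr_{\le D_*}(K_r)^2\le m\sum_{L=r}^{3D_*}\big((CL)^{11}m^{-\varepsilon}\big)^L
\le m\sum_{L\ge r}\big(m^{-\varepsilon/2}/2\big)^L\le m^{1-\varepsilon r/2}.\qedhere$$
\end{proof}

\subsection{Spectral limits}\label{sec:pf-spectral}

We use three standard facts.
\begin{itemize}
\item[(F1)] There are constants $B,c_0>0$ such that $\p\{\|M\|+\|W\|+\|Y\|>t\}\le e^{-c_0nt}$ for $t\ge B$. For fixed $t>2$, the probability that $\|W\|>t$ is exponentially small in $n$. If $\gamma=0$, then $\|X^\top X/n-I_m\|\to0$ in probability. See \cite[Chapter~4]{Ver18} and \cite{AGZ10}.

\item[(F2)] Let $\gamma>0$. The expected normalized traces of words in $(M,W)$ converge to the traces $\tau$ of the same words in a free pair $(\mathsf m,\mathsf w)$. Here $\mathsf w$ is standard semicircular, and $\mathsf m$ has a Marchenko--Pastur law supported in $[0,(1+\sqrt\gamma)^2]$. Every noncommutative polynomial $Q$ satisfies
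$$\tau(\mathsf wQ)=(\tau\otimes\tau)(\partial Q),$$
where $\partial$ is the derivation with $\partial\mathsf w=1\otimes1$ and $\partial\mathsf m=0$. See \cite[Section~5.4]{AGZ10} and \cite{Voi98}.

\item[(F3)] The law $\mu$ of $\mathsf y:=\theta\mathsf m+\mathsf w$ has a bounded density \cite{Bia97}.
\end{itemize}
For $\eta>0$, define $\chi_\eta(t):=\eta^2/(\eta^2+t^2)$.

\begin{proposition}\label{prop:spectral}
The measures $\nu_n$ in \eqref{eq:nu} converge weakly to a measure $\nu$, and
$$\nu\{(y,z):y\ne z\}=\cE(\theta,\gamma)\ge\frac{2}{(4+\theta(1+\sqrt\gamma)^2)^2}.$$
\end{proposition}

\begin{proof}
The moments of $\nu_n$ are $\frac1m\E\tr(MY^aMY^b)$. In both cases below, they converge to the moments of a measure $\nu$ supported in $[-2,2+\theta(1+\sqrt\gamma)^2]^2$. This implies weak convergence.

\paragraph{Case 1: $\gamma>0$.}
By (F2), the moments converge to $\gamma^{-1}\tau(\mathsf m\mathsf y^a\mathsf m\mathsf y^b)$. They are those of a joint spectral measure of left and right multiplication by $\mathsf y$, which has the stated support. In the same way, let $\tilde\nu$ be the probability measure with moments $\tau(\mathsf w\mathsf y^a\mathsf w\mathsf y^b)$. Since $[\mathsf y,\mathsf w]=-\theta[\mathsf y,\mathsf m]$, we have $\tilde\nu=\gamma\theta^2\nu$ off the diagonal. It remains to show that $\tilde\nu$ gives mass $\int\xi^2\rmd\mu$ to the diagonal.

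Let $\xi_\eta(y):=2\int\frac{y-z}{(y-z)^2+\eta^2}\rmd\mu(z)$. By (F3) and the $L^2$ theory of the Hilbert transform, $\xi_\eta\to\xi$ in $L^2(\R)$ as $\eta\to0$, and hence in $L^2(\mu)$. For a polynomial $p$, (F2) gives
\begin{equation}\label{eq:conjugate}
\tau(\mathsf w\,p(\mathsf y))=\iint\frac{p(y)-p(z)}{y-z}\rmd\mu(y)\rmd\mu(z)
=\lim_{\eta\to0}\int p\,\xi_\eta\rmd\mu=\int p\,\xi\rmd\mu .
\end{equation}
Now apply (F2) to $Q=p(\mathsf y)\,\mathsf w\,q(\mathsf y)$, and use \eqref{eq:conjugate} on the two terms that still contain $\mathsf w$. For $g(y,z)=p(y)q(z)$, the result is
$$\int g\rmd\tilde\nu=\iint\Big[g(y,z)+\xi(z)\frac{g(y,z)-g(z,z)}{y-z}+\xi(y)\frac{g(y,y)-g(y,z)}{y-z}\Big]\rmd\mu(y)\rmd\mu(z).$$
Both sides are linear in $g$ and continuous in the $C^1$ norm on a compact square. So the identity also holds for $g(y,z)=\chi_\eta(y-z)$, where it reads
$$\int\chi_\eta(y-z)\rmd\tilde\nu=\iint\chi_\eta(y-z)\rmd\mu(y)\rmd\mu(z)+\int\xi\,\xi_\eta\rmd\mu .$$
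Let $\eta\to0$. The first term on the right vanishes because $\mu$ has no atoms, and the second tends to $\int\xi^2\rmd\mu$.

\paragraph{Case 2: $\gamma=0$.}
Put $U:=X/\sqrt n$. Let $w_j$ be the moments of the semicircle law, and let $S(\zeta):=\sum_jw_j\zeta^{-j-1}$. For fixed $j$, the diagonal entries of $W^j$ tend to $w_j$ in $L^2$, and its off-diagonal entries have second moment $O(1/n)$. Since $W$ is rotationally invariant and $\|U^\top U-I_m\|\to0$, we get
$$\tfrac1m\E\|U^\top W^jU-w_jI_m\|_F^2\to0 .$$
Expanding $Y=W+\theta UU^\top$ writes $U^\top Y^jU$ as a sum of products of such matrices. All operator norms have bounded moments by (F1), so we may replace the factors by their limits one at a time. This gives
\begin{equation}\label{eq:scalar}
\tfrac1m\E\|U^\top Y^jU-\sigma_jI_m\|_F^2\to0,\qquad\text{where}\quad
\sum_j\sigma_j\zeta^{-j-1}=\frac{S(\zeta)}{1-\theta S(\zeta)} .
\end{equation}
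The last function equals $1/(\zeta-\theta-S(\zeta))$, and it is the Stieltjes transform of a probability measure $\sigma$. This measure consists of a density on $[-2,2]$ and, if $\theta>1$, an atom at $\theta+\theta^{-1}$. The mass of the atom is the residue $1-\theta^{-2}$. Since $\tr(MY^aMY^b)=\tr(U^\top Y^aU\cdot U^\top Y^bU)$, we obtain $\nu=\sigma\otimes\sigma$. Its mass off the diagonal is $1-(1-\theta^{-2})_+^2$.

\medskip
Finally, in both cases,
$$\int(y-z)^2\rmd\nu_n=\frac1m\E\|[W,M]\|_F^2=\frac2m\E\Big[\tr M^2-\frac{(\tr M)^2}{n}\Big]\to2 .$$
Combined with the bound on the support of $\nu$, this gives the stated inequality.
\end{proof}

\subsection{Denoising lower bound}\label{sec:pf-lower}

For random matrices, write $\langle A,A'\rangle_*:=\frac1m\E\langle A,A'\rangle$, and let $\|\cdot\|_*$ be the associated norm. A direct computation gives $\|M\|_*^2\to1+\gamma$. The operator $\ad_Y:A\mapsto[Y,A]$ is self-adjoint for the entrywise inner product.

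\begin{lemma}\label{lem:bounded}
If $H=H(Y)$ is a matrix of degree at most $D\le\sqrt n$, then $\|[Y,H]\|_*\le C\|H\|_*$.
\end{lemma}

\begin{proof}
It is enough to show that $\E[\|Y\|^2f(Y)^2]\le C$ for a scalar polynomial $f$ of degree at most $D$ with $\|f(Y)\|_2=1$. The event $\|Y\|\le B$ contributes at most $B^2$.

By Markov's inequality and (F1), there is a deterministic $M_0$ with $\|M_0\|\le B$ and $\E f(\theta M_0+W)^2\le2$. Expand $W\mapsto f(\theta M_0+W)$ in orthonormal Hermite polynomials. There are at most $n^{CD}$ terms, and each coefficient is at most $\sqrt2$ in absolute value. Hence $|f(Y)|\le(n(2+\|Y\|))^{CD}$ for every $Y$. By the tail bound in (F1), the event $\|Y\|>B$ contributes $o(1)$.
\end{proof}

\begin{proposition}\label{prop:rotation}
If $H=H(Y)$ is a matrix of degree at most $D_*$, then
$$|\langle[Y,M],H\rangle_*|\le m^{-\varepsilon/2}\|H\|_* .$$
\end{proposition}

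\begin{proof}
The matrix $[Y,M]=[W,M]$ has zero diagonal. By the Cauchy--Schwarz inequality over its entries, it suffices to prove
\begin{equation}\label{eq:entry}
\big|\E\big[[W,M]_{ij}f(Y)\big]\big|\le n^{-1}m^{1/2-\varepsilon/2}
\end{equation}
for $i\ne j$ and every $f$ of degree at most $D_*$ with $\|f(Y)\|_2=1$.

\paragraph{Step 1: integration by parts.}
View $f$ as a function on the Euclidean space of symmetric matrices. On this space, $W$ is Gaussian with covariance $2/n$ times the identity. Let $A:=e_ie_j^\top-e_je_i^\top$, where $e_i,e_j$ are standard basis vectors. Then $[A,M]$ is symmetric, and $2[W,M]_{ij}=\langle W,[A,M]\rangle$. Gaussian integration by parts gives
$$\E\big[[W,M]_{ij}f(Y)\big]=\frac1n\E\langle\nabla f(Y),[A,M]\rangle
=\frac1{\theta n}\sum_{a=1}^m\E\big[(X_{ja}\partial_{ia}-X_{ia}\partial_{ja})f(Y)\big],$$
where $\partial_{ia}:=\partial/\partial X_{ia}$. The second equality holds because $\theta[A,M]$ is the derivative of $Y$ when $X$ moves in the direction $AX$.

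Let $\kappa_\ell$ be the cumulants of $\sP$. They satisfy $|\kappa_\ell|\le(C\ell)^\ell$, since the cumulant generating function is holomorphic near $0$. For $z\sim\sP$ and a polynomial $g$, the classical cumulant expansion (see \cite{KKP96}) states that
$$\E[z\,g(z)]=\sum_{\ell\ge1}\frac{\kappa_\ell}{(\ell-1)!}\E[g^{(\ell-1)}(z)].$$
Apply it to $X_{ja}$ and to $X_{ia}$. We have $\kappa_1=0$, and the terms with $\ell=2$ cancel. Hence
\begin{equation}\label{eq:cumulant}
\E\big[[W,M]_{ij}f(Y)\big]=\frac1{\theta n}\sum_{\ell=3}^{2D_*}\kappa_\ell(\Delta^{ij}_\ell-\Delta^{ji}_\ell),
\qquad
\Delta^{ij}_\ell:=\sum_{a=1}^m\frac{\E[\partial_{ia}\partial_{ja}^{\ell-1}f(Y)]}{(\ell-1)!}.
\end{equation}

\paragraph{Step 2: reduction to the tensors $K_r$.}
Adding $t_1e_i+t_2e_j$ to the column $x=x^{(a)}$ changes $Y$ by $\theta/n$ times
$$t_1(e_ix^\top+xe_i^\top)+t_2(e_jx^\top+xe_j^\top)+t_1^2e_ie_i^\top+t_2^2e_je_j^\top+t_1t_2(e_ie_j^\top+e_je_i^\top).$$
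The $a$th summand of $\Delta^{ij}_\ell$ is the expected coefficient of $t_1t_2^{\ell-1}$ in the Taylor expansion of $f$ along this change.

Expanding multilinearly, this coefficient is a sum of at most $6^\ell$ terms. In each term, a derivative $\nabla^bf(Y)$ with $b\le\ell$ is applied to $r$ matrices that are linear in $x$ and to $b-r$ constant matrices, where $r+2(b-r)=\ell$. Such a term has the form
$$\frac{(\theta/n)^b}{b!}\langle F(Y),x^{\otimes r}\rangle .$$
Here $F$ has degree at most $D_*$, does not depend on $a$, and satisfies $\|F\|_F\le2^b\|\nabla^bf\|_F$. Summing over $a$ replaces $x^{\otimes r}$ by $n^{r/2}K_r$.

Conditionally on $X$, the Hermite expansion in $W$ gives $\E\|\nabla^bf(Y)\|_F^2\le(nD_*)^b$. Conditionally on $W$, the tensor $F(Y)$ has degree at most $D_*$ in $M$. Hence $|\E\langle F(Y),K_r\rangle|\le\Corr_{\le D_*}(K_r)\,(\E\|F(Y)\|_F^2)^{1/2}$. Each term therefore contributes to $\Delta^{ij}_\ell$ at most
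\begin{equation}\label{eq:term}
(2\theta\sqrt{D_*})^b\cdot n^{-(\ell-r)/4}\,\Corr_{\le D_*}(K_r)
\end{equation}
in absolute value.

\paragraph{Step 3: summation.}
We claim that
\begin{equation}\label{eq:gain}
n^{-(\ell-r)/4}\,\Corr_{\le D_*}(K_r)\le Cm^{1/2-\varepsilon\ell/4}.
\end{equation}
For $r\ge3$, this follows from Theorem~\ref{thm:factor} and $m^\varepsilon\le n$. For $r\le2$, bound the correlation by $(\E\|K_r\|_F^2)^{1/2}$. This is at most $C\sqrt m$ for $r\in\{1,2\}$, and it equals $m\le C\sqrt{mn}$ for $r=0$. Since $\ell\ge3$ and $\ell-r$ is even, the left side of \eqref{eq:gain} is at most $C\sqrt m\,n^{-\ell/8}$ in all three cases. This proves the claim.

Combining \eqref{eq:cumulant}, \eqref{eq:term}, and \eqref{eq:gain}, the left side of \eqref{eq:entry} is at most
$$\frac{\sqrt m}{n}\sum_{\ell\ge3}\big(CD_*^{3/2}m^{-\varepsilon/4}\big)^\ell
\le\frac{\sqrt m}{n}\sum_{\ell\ge3}\big(Cm^{-\varepsilon/5}\big)^\ell\le n^{-1}m^{1/2-\varepsilon/2}.\qedhere$$
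\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $F_d$ be the orthogonal projection of $M$ onto the matrices of degree at most $d$ in $Y$. The increments $F_{d+1}-F_d$ are orthogonal, so $\sum_d\|F_{d+2}-F_d\|_*^2\le2\|M\|_*^2$. Hence there is an integer $d\in[D_*/2,D_*-2]$ with
$$\|F_{d+2}-F_d\|_*^2\le C/D_* .$$
Put $F:=F_d$ and $H:=[Y,F]$. The matrix $[Y,H]$ has degree at most $d+2$, so it is orthogonal to $M-F_{d+2}$. Therefore
$$\|H\|_*^2=\langle F,[Y,H]\rangle_*=\langle[Y,M],H\rangle_*-\langle F_{d+2}-F_d,[Y,H]\rangle_* .$$
Proposition~\ref{prop:rotation} and Lemma~\ref{lem:bounded} now give
$$\|[Y,F]\|_*\le m^{-\varepsilon/2}+CD_*^{-1/2}=o(1).$$

Fix $\eta>0$. By functional calculus for $\ad_Y$,
$$M=\chi_\eta(\ad_Y)M+[Y,A_\eta],\qquad A_\eta:=\frac{\ad_Y}{\eta^2+\ad_Y^2}M .$$
We have $\|A_\eta\|_*\le\|M\|_*/(2\eta)$. Also, since $\chi_\eta^2\le\chi_\eta$, we have $\|\chi_\eta(\ad_Y)M\|_*^2\le\int\chi_\eta(y-z)\rmd\nu_n$. It follows that
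\begin{align*}
\|F\|_*^2=\langle F,M\rangle_*&=\langle F,\chi_\eta(\ad_Y)M\rangle_*+\langle[Y,F],A_\eta\rangle_*\\
&\le\frac12\|F\|_*^2+\frac12\int\chi_\eta(y-z)\rmd\nu_n+o(1).
\end{align*}
The total mass of $\nu_n$ is $\|M\|_*^2$, and $D\le d$. Hence
$$\MMSE_{\le D}\ge\|M\|_*^2-\|F\|_*^2\ge\int\big(1-\chi_\eta(y-z)\big)\rmd\nu_n-o(1).$$
Let $n\to\infty$ and then $\eta\to0$. By Proposition~\ref{prop:spectral}, the right side tends to $\cE(\theta,\gamma)$.
\end{proof}

\subsection{Denoising upper bound}\label{sec:pf-upper}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
First let $\gamma>0$. For a fixed polynomial $p$, take $F:=(Y-p(Y))/\theta$. By (F2) and \eqref{eq:conjugate},
$$\|F-M\|_*^2=\frac{\|W-p(Y)\|_*^2}{\theta^2}\to\frac{1-2\int p\,\xi\rmd\mu+\int p^2\rmd\mu}{\gamma\theta^2}
=\cE(\theta,\gamma)+\frac{\int(p-\xi)^2\rmd\mu}{\gamma\theta^2}.$$
Polynomials are dense in $L^2(\mu)$, so the last term can be made arbitrarily small.

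Now let $\gamma=0$. If $\theta\le1$, take $F=0$. Otherwise, put $a:=1-\theta^{-2}$ and fix $2<y_1<y_2<y_3<\theta+\theta^{-1}<B$, enlarging $B$ if necessary. Define a polynomial of degree at most $k=\lceil C\log n\rceil$ by
$$p(y):=\p\Big\{\mathrm{Bin}\Big(k,\frac{y+B}{2B}\Big)\ge k\,\frac{y_2+B}{2B}\Big\},\qquad y\in[-B,B].$$
It takes values in $[0,1]$ on $[-B,B]$. For large $C$, Hoeffding's inequality gives $p\le1/n$ on $[-B,y_1]$ and $p\ge1-1/n$ on $[y_3,B]$.

By (F1), we may restrict to the event $\|Y\|\le B$, $\|W\|\le y_1$ at a cost of $o(1)$. On this event, at most $m$ eigenvalues of $Y$ exceed $y_1$, because $M$ has rank at most $m$. Thus $\|p(Y)\|_*^2\le1+o(1)$. By \eqref{eq:scalar}, the positive measures $\frac1m\E\sum_l\langle u_l,Mu_l\rangle\delta_{\lambda_l}$ converge weakly to $\sigma$. Hence $\langle p(Y),M\rangle_*\ge\sigma((y_3,B))-o(1)=a-o(1)$. The estimator $F:=a\,p(Y)$ therefore has error at most $1-a^2+o(1)$.
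\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bayes}]
Write $e_n(t)$ for the value of $\MMSE$ at $\theta=\sqrt t$. It is nonincreasing in $t$. For a random vector $V$ of finite variance observed as $\sqrt t\,V$ plus standard Gaussian noise, the derivative of the mutual information in $t$ is half the minimum mean squared error \cite{GSV05}. Apply this with $V=\sqrt{n/2}\,M$. The mutual information is at most the entropy $nmH(\sP)$ of $X$, so
$$\int_0^\infty e_n(t)\rmd t\le4H(\sP).$$
Monotonicity gives $e_n(t)\le4H(\sP)/t$, which is the first claim.

By Fatou's lemma, the nonincreasing function $e(t):=\liminf_ne_n(t)$ is integrable. Hence $t\,e(t)\to0$ as $t\to\infty$. On the other hand, $\theta^2\cE(\theta,\gamma)$ stays bounded away from zero as $\theta\to\infty$, by Proposition~\ref{prop:spectral}. This proves the second claim.
\end{proof}

\end{document}
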